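# Strongly Polynomial Operator Scaling with Application to Matrix Normal Likelihood and Brascamp–Lieb Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Operator scaling asks for row and column transformations that turn both pooled second moment matrices of a collection of matrices into the identity. It underlies Kronecker covariance estimation, noncommutative identity testing and the computation of Brascamp–Lieb constants. The known polynomial algorithms use a number of arithmetic operations that grows with the bit length of the data, and Garg, Gurvits, Oliveira and Wigderson asked whether this dependence can be removed. We show that it can. Given $m$ matrices of size $n\times n$, our deterministic procedure returns either a scaling with error at most $\epsilon$ or a subspace certifying that the data are not scalable. It uses $\mathrm{poly}\{n,m,\log(1/\epsilon)\}$ arithmetic operations and comparisons, and on rational data all intermediate numbers have polynomial length. We first give an oracle procedure, which needs a rough scaling in advance. We then give a data-driven procedure, which builds the rough scaling from regression residuals and pooled covariances. As applications, we maximize the matrix normal likelihood and approximate Brascamp–Lieb constants at an arithmetic cost that does not depend on the entries of the data matrices.

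**Key Words:** Capacity; Kronecker covariance; Noncommutative rank; Operator scaling; Strongly polynomial algorithm; Whitening.

## 1 Introduction

Whitening the rows and the columns of matrix data simultaneously is a task shared by several fields. In statistics it is the maximum likelihood fit of a Kronecker product covariance (Dutilleul, 1999; Améndola et al., 2021). Under the name operator scaling, it decides whether a matrix in noncommuting variables is invertible (Gurvits, 2004; Garg et al., 2020), and it computes optimal constants in Brascamp–Lieb inequalities (Garg et al., 2018). In all these settings the data may be arbitrarily ill conditioned, and one would like the amount of arithmetic to be unaffected.

Specifically, let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and let $A=(A_1,\ldots,A_m)$ be a tuple of $n\times n$ matrices over $\mathbb K$. Write $LAR=(LA_kR)_k$, and define
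$$
\Phi_A(X)=\sum_kA_kXA_k^*,\qquad \mathrm{cap}(A)=\inf_{X\succ0}\frac{\det\Phi_A(X)}{\det X},
$$
$$
\mathrm{ds}(A)=\max\Big\{\Big\|\sum_kA_kA_k^*-I\Big\|_F,\ \Big\|\sum_kA_k^*A_k-I\Big\|_F\Big\}.
$$
An *$\epsilon$-scaling* is a pair of invertible matrices with $\mathrm{ds}(LAR)\le\epsilon$. A *shrunk subspace* is a subspace $\mathcal U$ with $\dim\sum_kA_k\mathcal U<\dim\mathcal U$. It rules out $\epsilon$-scalings for $\epsilon<1/(2n)$. The problem is to find one of these two objects.

An algorithm for this problem is *strongly polynomial* if it meets two requirements. It performs $\mathrm{poly}\{n,m,\log(1/\epsilon)\}$ additions, subtractions, multiplications, divisions and comparisons of real numbers. On rational data, every number it produces has length polynomial in the input length and $\log(1/\epsilon)$. Square roots and the floor function are not available. Garg et al. (2020) asked whether the strongly polynomial algorithm of Linial et al. (2000) for nonnegative matrices extends to operators.

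Several lines of work bear on this question. For general integer data of bit length $b$, Garg et al. (2020) obtained a running time polynomial in $n,m,b$ and $1/\epsilon$. Allen-Zhu et al. (2018) replaced $1/\epsilon$ by $\log(1/\epsilon)$. Both iteration bounds grow with $b$. For the special case of frames, the dependence on $b$ was removed by Diakonikolas et al. (2023), with a randomized algorithm polynomial in $1/\epsilon$, and by Dadush and Ramachandran (2024), with a deterministic one polynomial in $\log(1/\epsilon)$. The algebraic algorithm of Ivanyos et al. (2018) finds shrunk subspaces but does not give a scaling. Hirai and Ikeda (2022) gave a strongly polynomial algorithm for a weighted version of that algebraic problem, in which each $A_k$ carries one known weight. Franks et al. (2026) and He and Cheng (2026) proved statistical guarantees free of condition numbers, but for Gaussian samples rather than arbitrary data. To our knowledge, no strongly polynomial algorithm for general operators was known, even allowing randomization and polynomial dependence on $1/\epsilon$.

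Our problem is related to the treatment of matrix data by Xia and Li (2017). They remove the dependence along one axis by whitening with a covariance pooled over the other. They then read entries of an inverse matrix from products of regression residuals, and show that the resulting data-driven procedure matches an oracle that knows the whitening. We borrow their terminology and also whiten by pooled covariances, but we treat deterministic data, one row and one column at a time. The new row and column are regressed on the block already treated. A product of residuals measures the scale of what remains, and two pooled covariances supply a rough whitening of the enlarged block.

Our main result, Theorem 4, is a deterministic strongly polynomial algorithm for all inputs. Two ingredients make it work. First, a fixed amount of linear algebra gives a rough whitening of each enlarged block, whatever the magnitudes in the new row and column. Second, a whitened block can be summarized by a *probe* whose length and quality depend only on $n$ and $m$. Only the probe is carried forward, so neither errors nor bit lengths accumulate.

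We use the following notation. For a matrix, $\|\cdot\|$ is the operator norm, $s_1\ge s_2\ge\cdots$ are the singular values, and $\wedge^j$ is the $j$th exterior power. The matrix units are $E_{ab}$. For a tuple, $|A|^2=\sum_k\|A_k\|_F^2$. A probe of size $d$ is a tuple $Z$ of $m$ matrices of size $d\times d$ with $\sum_k\|Z_k\|^2\le1$. We put $A[Z]=\sum_kA_k\otimes Z_k$, so that $\|A[Z]\|\le|A|$. The *blocks* of $\sum_{a,b}B_{ab}\otimes E_{ab}$ are the $B_{ab}$. Each occurrence of $\mathrm{poly}$ is a fixed polynomial with absolute nonnegative coefficients. Complex numbers are stored as pairs of reals, and $\epsilon<1$ is a power of $1/2$.

## 2 Methodology

### 2.1 Whitening by pooled covariances

For a fixed $R$, the rows of $AR$ are whitened by the inverse square root of the pooled covariance $\Phi_A(RR^*)$. We replace square roots by column selection. Given a list of vectors in $\mathbb K^s$, repeatedly choose the vector farthest from the span of those already chosen, until the list is spanned. Let $\mathrm{sel}(\cdot)$ be the matrix of chosen vectors. This is Gram–Schmidt with pivoting, and it needs only squared distances.

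We also pool over products. For a tuple $D$ of $s\times s$ matrices and a list $x$ of vectors, put
$$
F_0=\mathrm{sel}(x),\qquad F_{j+1}=\mathrm{sel}(x,\ \text{the columns of all }D_lF_j),\qquad \mathrm{pool}(D,x)=F_{s^2-1}.
$$
Lemma 2 shows that $\mathrm{pool}(D,x)$ is an approximate square root of $\sum_{j<s^2}\Phi_D^j(\sum_ix_ix_i^*)$. Propagating a basis in this way follows Raz and Shpilka (2005).

### 2.2 Residual statistics

Let $A^{(r)}$ be the tuple of leading $r\times r$ submatrices, where $0\le r<n$. Suppose that $Z$ is a probe of size $d$ and that $M=A^{(r)}[Z]$ is invertible. For $i>r$, let $\hat A$ be the subtuple on rows $1,\ldots,r,i$ and columns $1,\ldots,r+1$. Write
$$
\hat A[Z]=\begin{pmatrix}M&M_{12}\\M_{21}&M_{22}\end{pmatrix},\quad
\mathbf B=\begin{pmatrix}M^{-1}&0\\0&0\end{pmatrix},\quad
\mathbf x=\begin{pmatrix}-M^{-1}M_{12}\\I\end{pmatrix},\quad
\mathbf y=\begin{pmatrix}-M_{21}M^{-1}&I\end{pmatrix}. \tag{1}
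$$
Multiplication by $\mathbf x$ and $\mathbf y$ forms the residuals of the new columns and rows after regression on the old ones. The blocks of $\mathbf B,\mathbf x,\mathbf y$ are square matrices $B_{ab}$, column vectors $x_{ab}$ and row vectors $y_{ab}$, all of dimension $r+1$. Define
$$
F=\mathrm{pool}\{(B_{ab}\hat A_k),(x_{ab})\},\qquad t_i=\text{an entry of largest modulus among all }y_{ab}\hat A_kF. \tag{2}
$$
The matrix $F$ does not depend on $i$, because the last column of each $B_{ab}$ is zero.

If $t=t_i\ne0$, let $C$ be the tuple consisting of all $B_{ab}$ and all $x_{ab}y_{a'b'}/t$. The rough whitening of $\hat A$ is
$$
R=\mathrm{pool}\{(C_l\hat A_k),(e_1,\ldots,e_{r+1})\},\qquad
L^{-1}=mn2^n\,\mathrm{sel}(\text{the columns of all }\hat A_kR). \tag{3}
$$

**Remark 1.** Whether $t_i$ vanishes is decided by the Wong sequences of Ivanyos et al. (2017, 2018); see also the Schur complement approach of Chatterjee and Mukhopadhyay (2023). What we add is that the value of $t_i$ is the correct scale for (3).

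### 2.3 Scaling procedure

Put $d_r=2^{25}r^{12}$. The data-driven procedure is as follows.

**Step 1.** Set $r=0$, and let $Z$ be the zero probe of size one.

**Step 2.** Compute $F$ and $t_{r+1},\ldots,t_n$. If all $t_i$ vanish, return the range of $F$, embedded in the first $r+1$ coordinates of $\mathbb K^n$. Otherwise move a row with $t_i\ne0$ to position $r+1$.

**Step 3.** Compute $L$ and $R$ by (3).

**Step 4.** Apply the oracle procedure of Theorem 1 to $LA^{(r+1)}R$. If $r+1=n$, use accuracy $\epsilon$ and return the composed scaling, including the row permutation. Otherwise use accuracy $1/(2d_{r+1})$.

**Step 5.** From the scaled block, compute a new probe $Z$ by Theorem 2. Discard the scalings, increase $r$ by one, and go to Step 2.

## 3 Theory

### 3.1 Regularity conditions

The analysis alternates between two conditions, each with an integer parameter $K\ge1$.

**(C1)** $|A|\le1$ and $\mathrm{cap}(A)\ge2^{-K}$.

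**(C2)** $Z$ is a probe over $\mathbb K$, and there exist invertible $L_0,R_0$ with $|L_0AR_0|\le1$ and $\|\{(L_0AR_0)[Z]\}^{-1}\|\le2^K$.

Condition (C1) says that a rough scaling has already been applied. Condition (C2) is unchanged by scaling $A$, and $L_0,R_0$ need not be known. It is vacuous for the empty block. Neither condition is imposed on the input in Theorem 4.

### 3.2 Oracle procedure

**Theorem 1.** *Assume (C1), with $K$ known. Then an $\epsilon$-scaling can be computed in $\mathrm{poly}\{n,m,K,\log(1/\epsilon)\}$ operations. Its entries are rational, and their lengths obey a bound of the same form.*

### 3.3 Data-driven procedure

The next theorem turns a whitened tuple into a short probe.

**Theorem 2.** *There is a polynomial $K_0(n,m)$ with the following property. If $\mathrm{ds}(A)\le1/(2d_n)$, then in $\mathrm{poly}(n,m)$ operations one can compute a probe satisfying (C2) with $K=K_0(n,m)$. Its size is at most $2d_n$, and its entries are rational of length $\mathrm{poly}(n,m)$.*

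A probe for one block, in turn, gives a rough scaling of the next.

**Theorem 3.** *Suppose that $A^{(r)}$ and a probe $Z$ of size $d$ satisfy (C2).*

*(i) If $t_i=0$ for all $i>r$, then the range of $F$ is a shrunk subspace of $A$.*

*(ii) If $t_i\ne0$, then (3) defines invertible matrices, and $L\hat AR$ satisfies (C1) with parameter $\mathrm{poly}(n,m,d,K)$.*

Together these results remove the need for an oracle.

**Theorem 4.** *For every tuple $A$ over $\mathbb K$, the procedure of Section 2.3 returns a shrunk subspace or an $\epsilon$-scaling over $\mathbb K$. It is deterministic and uses $\mathrm{poly}\{n,m,\log(1/\epsilon)\}$ arithmetic operations and comparisons. On rational data, all intermediate numbers have length polynomial in the input length and $\log(1/\epsilon)$.*

**Corollary 1.** *In strongly polynomial time one can decide whether $\mathrm{cap}(A)=0$ and, if it is positive, find $X\succ0$ with $\det\Phi_A(X)/\det X\le e^{\epsilon}\,\mathrm{cap}(A)$.*

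## 4 Applications

Let $A_{jk}$ be real $n_j\times q$ matrices, $1\le k\le m$. Let $c$ and the $c_j$ be positive integers with $\sum_jc_jn_j=cq$. For $Q\succ0$, put
$$
f(Q)=\sum_jc_j\log\det\Big(\sum_kA_{jk}QA_{jk}^{T}\Big)-c\log\det Q.
$$

**Corollary 2.** *With $\mathrm{poly}\{c,q,m,\log(1/\epsilon)\}$ operations, on numbers of polynomial length when the data are rational, one can determine that $\inf f=-\infty$ or find $Q$ with $f(Q)\le\inf f+\epsilon$.*

Consider observations $X_1,\ldots,X_m\in\mathbb R^{p\times q}$ and the centered matrix normal model with column precision $Q$. The best row precision is $mq(\sum_kX_kQX_k^T)^{-1}$. Up to a constant, the profile log-likelihood is $-mf(Q)/2$, with a single index $j$, $c_1=q$ and $c=p$. Hence, for every data set, one can detect an unbounded likelihood or maximize the log-likelihood to within $\epsilon$ in strongly polynomial time.

Next take $m=1$. By the theorem of Lieb (1990), the Brascamp–Lieb constant of surjective maps $A_{j1}$ with exponents $c_j/c$ is $\exp\{-\inf f/(2c)\}$. It can therefore be approximated to relative error $\epsilon$ with $\mathrm{poly}\{c,q,\log(1/\epsilon)\}$ operations. The operation count of Garg et al. (2018) depends in addition on the bit length of the maps.

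## 5 Discussion

We have shown that the arithmetic cost of operator scaling can be bounded independently of the conditioning of the data. The exponents in our bounds are large, and we make no claim about practical speed.

Two limitations remain. Corollary 2 is polynomial in the denominator $c$ rather than in $\log c$, so it does not contain the result of Dadush and Ramachandran (2024) for frames with arbitrary marginals. Also, the residuals in (1) rely on matrix inversion, and the argument does not cover the simultaneous scaling of three or more modes of a tensor.

## 6 Appendix: Proofs

### 6.1 Technical Lemmas

The first lemma collects standard facts about capacity; see Gurvits (2004) and Garg et al. (2020). We include proofs to fix the constants.

**Lemma 1.** *Put $a_{ij}=\sum_k|(A_k)_{ij}|^2$.*

*(i) We have $\mathrm{cap}(LAR)=|\det L\det R|^2\mathrm{cap}(A)$ and*
$$\mathrm{cap}(A)=\inf\{(|LAR|^2/n)^n:|\det L\det R|=1\}.$$
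*Every complex probe of size $d$ satisfies $|\det A[Z]|^{2/d}\le\mathrm{cap}(A)$.*

*(ii) Some permutation $\pi$ has $\prod_ia_{i\pi(i)}\ge n^{-n}\mathrm{cap}(A)$. A tuple with a shrunk subspace has capacity zero.*

*(iii) If $\mathrm{ds}(A)\le\epsilon<1/(2n)$, then $(1-2n\epsilon)^n\le\mathrm{cap}(A)\le\det\Phi_A(I)\le(1+\epsilon)^n$.*

*Proof.* (i) The first identity is a change of variables. The second follows by minimizing over $L$ with the arithmetic–geometric mean inequality. The same inequality gives $|\det A[Z]|^{2/(nd)}\le\|A[Z]\|_F^2/(nd)\le|A|^2/n$. The left side is unchanged by scalings with $|\det L\det R|=1$.

(ii) Fix $\zeta>0$, and let $\Pi=\max_\pi\prod_i(a_{i\pi(i)}+\zeta)$. Duality for the assignment problem gives positive $p_i,q_j$ with $p_iq_j(a_{ij}+\zeta)\le1$ and $\prod_ip_iq_i=1/\Pi$. Scaling by $\mathrm{diag}(\sqrt{p_i})$ and $\mathrm{diag}(\sqrt{q_j})$ and using (i) gives $\mathrm{cap}(A)/\Pi\le n^n$. Now let $\zeta\to0$. In orthonormal bases adapted to a shrunk subspace and its image, every permutation meets a zero of $(a_{ij})$.

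(iii) The upper bounds are immediate. For the lower bound, $\mathrm{ds}$ is unitarily invariant, so it suffices to treat diagonal $L,R$ in (i). The row and column sums of $(a_{ij})$ are within $\epsilon$ of one. Hence, for all index sets $S,T$,
$$\sum_{i\in S,\,j\in T}a_{ij}\ge|S|+|T|-n-2n\epsilon.$$
The left side is therefore at least $(1-2n\epsilon)(|S|+|T|-n)$. By the max-flow min-cut theorem, $a_{ij}\ge(1-2n\epsilon)b_{ij}$ for a doubly stochastic matrix $(b_{ij})$. Finally, $\sum_{i,j} p_iq_jb_{ij}\ge n$ whenever $\prod_ip_iq_i=1$. ∎

**Lemma 2.** *(i) If $F=\mathrm{sel}(v_1,\ldots,v_J)$ with $v_j\in\mathbb K^s$, then $FF^*\preceq\sum_jv_jv_j^*\preceq J4^sFF^*$.*

*(ii) Let $F=\mathrm{pool}(D,x)$, where $D$ and $x$ have at most $J$ members each, and let $X=\sum_ix_ix_i^*$. Then*
$$FF^*\preceq\sum_{j<s^2}\Phi_D^j(X)\preceq2^{\mathrm{poly}(s,J)}FF^*.$$
*Each column of $F$ is a product of fewer than $s^2$ members of $D$ applied to a member of $x$. The range of $F$ is the smallest $D$-invariant subspace containing $x$.*

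*Proof.* (i) Write $F=\tilde FT$, where $\tilde F$ has orthogonal columns and $T$ is unit upper triangular. By the pivoting rule, every $v_j$ has coordinates of modulus at most one in the basis $\tilde F$. In particular, this bounds the entries of $T$. Back substitution gives $v_j=Fc$ with $\|c\|^2\le4^s$, so $v_jv_j^*\preceq4^sFF^*$. The lower bound holds because $F$ is a sublist.

(ii) By (i),
$$F_{j+1}F_{j+1}^*\preceq X+\Phi_D(F_jF_j^*)\preceq J(s+1)4^sF_{j+1}F_{j+1}^*.$$
Since $\Phi_D$ preserves the semidefinite order, the bounds follow by induction, as does the description of the columns. The ranges of the $F_j$ increase until they become invariant, which takes at most $s-1$ steps. ∎

The regularity lemma of Ivanyos et al. (2017), proved with cyclic division algebras, says that the largest rank of $A[Z]$ over probes of size $d$ is a multiple of $d$. We need the following version for singular values.

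Let $\omega=e^{2\pi\mathrm i/d}$ and $U=\mathrm{diag}(1,\omega,\ldots,\omega^{d-1})$. Let $V$ be the cyclic shift with $UV=\omega VU$. Expand a probe as $Z_k=\sum_{0\le a,b<d}c_{kab}U^aV^b$. With $J=nd^2$, put
$$
Z_k^{(x)}=d^{-2}x^{-J^2}\sum_{a,b}c_{kab}\,x^{a+Jb}\,U^aV^b,\qquad x\in\{(16J^4)^h:\ h=0,1,\ldots,J^5\}. \tag{4}
$$
Each $Z^{(x)}$ is a complex probe, since $|c_{kab}|\le\|Z_k\|$ and $a+Jb<J^2$.

**Lemma 3.** *If $|A|\le1$ and $s_{(n-1)d+1}(A[Z])\ge2^{-K}$, then some probe in (4) satisfies $s_{nd}(A[Z^{(x)}])\ge2^{-\mathrm{poly}(n,d,K)}$.*

*Proof.* Let $M(x,y)=\sum_{k,a,b}c_{kab}x^ay^bA_k\otimes U^aV^b$. For $1\le j\le nd$, expand
$$\wedge^jM(x,y)=\sum_{0\le a,b<J}C^{(j)}_{ab}x^ay^b.$$
Conjugating $M(x,y)$ by $I\otimes U$ replaces $y$ by $\omega y$, and conjugating by $I\otimes V^{-1}$ replaces $x$ by $\omega x$. Thus conjugation by either of the unitaries $\wedge^j(I\otimes U)$ and $\wedge^j(I\otimes V)$ multiplies each coefficient $C=C^{(j)}_{ab}$ by a root of unity. It follows that $C^*C$ commutes with both.

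These two unitaries commute up to the factor $\omega^j$. If $d\nmid j$, they have no common eigenvector, so every eigenspace of $C^*C$ has dimension at least two. Therefore
$$s_2(C^{(j)}_{ab})=s_1(C^{(j)}_{ab})\qquad\text{whenever }d\nmid j. \tag{5}$$

Set $y=x^J$, so that different terms have different degrees in $x$. Fix $j$ and two nonzero terms. The ratio of their norms lies strictly between $1/(4J^2)$ and $4J^2$ for at most one $x$ in (4). There are at most $J^5$ choices of $j$ and a pair of terms, so some $x$ avoids all these coincidences. At this $x$, and for every $j$, the norms of the other terms sum to at most one quarter of the norm of the largest term.

Write $M=M(x,x^J)$. Since $x\ge1$,
$$\|\wedge^jM\|\ge\tfrac34\max_{a,b}\|C^{(j)}_{ab}\|\ge\frac{3}{4J^2}\|\wedge^jA[Z]\|.$$
Take $j_0=(n-1)d+1$. As $\|M\|\le d^2x^{J^2}$, we obtain
$$s_{j_0}(M)\ge\|\wedge^{j_0}M\|/\|M\|^{j_0-1}\ge2^{-\mathrm{poly}(n,d,K)}.$$
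For $j_0\le j<nd$, (5) and Weyl's inequality give $s_2(\wedge^jM)\ge\frac35s_1(\wedge^jM)$. This says that $s_{j+1}(M)\ge\frac35s_j(M)$. Hence $s_{nd}(M)\ge(3/5)^ds_{j_0}(M)$, and dividing by $d^2x^{J^2}$ finishes the proof. ∎

The last lemma is the main scaling theorem of Allen-Zhu et al. (2018).

**Lemma 4.** *A deterministic Turing machine, given a tuple of positive capacity whose entries have rational real and imaginary parts, and a rational $\eta\in(0,1)$, computes a rational $\eta$-scaling in time polynomial in the input length and $\log(1/\eta)$.*

For real data the scaling may be taken real. Indeed, it is obtained as $R\approx X^{1/2}$ and $L\approx\Phi_A(X)^{-1/2}$ from a near-minimizer $X$ of the geodesically convex function $\log\det\Phi_A(X)-\log\det X$. The geometric mean of $X$ and its complex conjugate is real and is at least as good.

### 6.2 Proof of Theorem 1

Put $\gamma=2^{-K-2}n^{-n}$, $\eta=\{\epsilon/(20n^2)\}^2$ and $g=10n/(\gamma\eta)$. Let $\delta$ be the largest power of $1/2$ not exceeding $g^{-n-1}$.

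The entries of $A$ have modulus at most one. Bisection therefore gives a dyadic tuple $\bar A$ with $|\bar A-A|\le\delta$, using polynomially many comparisons. Append the $n^2$ matrices $\delta E_{ij}$ to $\bar A$, and call the result $A^\delta$. It has positive capacity, and its length is $\mathrm{poly}\{n,m,K,\log(1/\epsilon)\}$. Simulating the machine of Lemma 4 gives an $\eta$-scaling $(L,R)$ of $A^\delta$ within the stated bounds. We claim that
$$w:=\delta^2\|L\|^2\|R\|^2\le3n\eta. \tag{6}$$

After unitary changes of basis, $L=\mathrm{diag}(\sqrt{p_i})$ and $R=\mathrm{diag}(\sqrt{q_j})$. In these bases let $a_{ij}=\sum_k|(\bar A_k)_{ij}|^2\le4$. The matrix $b_{ij}=p_iq_j(a_{ij}+\delta^2)$ has row and column sums within $\eta$ of one.

Apply Lemma 1(ii) to $A$ in the same bases. Since $|A|\le1$, every factor in the resulting product is at least $4\gamma$. As $\delta\le\sqrt\gamma$, we may reorder the columns so that $a_{ii}\ge\gamma$ for all $i$. Then $p_iq_i\le2/\gamma$.

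Let $i_*$ and $j_*$ maximize $p_i$ and $q_j$, so that $w=\delta^2p_{i_*}q_{j_*}$. We may assume $w>\eta$. Then
$$p_{i_*}/p_{j_*}\ge\gamma\eta/(2\delta^2)\ge g^n.$$
Hence there is a set $S$, containing $i_*$ but not $j_*$, such that $p_j\ge gp_i$ for $j\in S$ and $i\notin S$. For such $i$ and $j$,
$$b_{ij}\le5p_iq_j\le10/(g\gamma)=\eta/n.$$
Comparing the row sums and the column sums over $S$ gives
$$w\le\sum_{i\in S,\,j\notin S}b_{ij}\le\sum_{i\notin S,\,j\in S}b_{ij}+2n\eta\le3n\eta,$$
which is (6).

The tuple $LA^\delta R$ has norm at most $\sqrt{2n}$. It differs from $LAR$, padded with zero matrices, by at most $\theta=2n\sqrt w$ in norm. Thus
$$\mathrm{ds}(LAR)\le\eta+2\sqrt{2n}\,\theta+\theta^2\le\epsilon.\qquad∎$$

### 6.3 Proof of Theorem 2

Let $d=d_n$. Suppose first that $A$ has rational entries of length $\mathrm{poly}(n,m)$ and that $\mathrm{ds}(A)\le1/d$. Then $|A|^2\le2n$. By the Cauchy–Schwarz inequality, $\|\Phi_A(H)\|_F\le(1+1/d)\|H\|_F$ for Hermitian $H$.

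We construct $A[Z]$ one block of $n$ rows at a time. Each block is regressed on the earlier ones, and we keep the pooled covariance of the residual space close to the identity. This is a derandomized greedy construction in the spirit of the nibble method of Rödl (1985).

*One step.* Let $\tau$ denote the partial trace over the second factor of $\mathbb K^n\otimes\mathbb K^d$. Let $P$ be the orthogonal projector onto the common kernel of the blocks already chosen. Suppose that $P$ has rank $nu$, where $d/(2n)<u\le d$. Put
$$\Gamma=\tau(P)/u,\qquad H=\Gamma-I,\qquad e=\|H\|_F,$$
and suppose that $e\le1/(100n)$. Initially $u=d$ and $e=0$. For signs $z_{ka}\in\{-1,1\}$, define
$$W=\sum_{k,a}z_{ka}A_k\otimes e_a^T,\qquad G=WPW^*/u,\qquad D_0=\tau(PW^*WP)/u,$$
$$\Xi=\mathrm{tr}\{H(\Gamma-D_0)\}+\mathrm{tr}(H^2D_0)+\tfrac12\|G-I\|_F^2.$$

Let the signs be uniform and four-wise independent. Since
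$$uG=\sum_{k,a,l,b}z_{ka}z_{lb}A_kP_{ab}A_l^*,$$
we have $\mathbb EG=\Phi_A(\Gamma)$ and
$$\mathbb E\|G-\mathbb EG\|_F^2\le2|A|^4\|P\|_F^2/u^2\le8n^3/u.$$
Also $\|\mathbb EG-I\|_F\le1/d+(1+1/d)e$. Since $\mathbb EW^*W=(\sum_kA_k^*A_k)\otimes I$, the matrix $\mathbb ED_0$ lies between $(1-1/d)\Gamma$ and $(1+1/d)\Gamma$. Consequently
$$\mathbb E\Xi\le\frac{ne}{d}+1.2e^2+\frac{4n^3}{u}+\frac12\Big(\frac1d+1.1e\Big)^2\le3e^2+\frac{5n^3}{u}<0.1. \tag{7}$$

Four-wise independent signs are supported on an explicit set of size $\mathrm{poly}(m,d)$ (Alon et al., 1986). Choose the member that minimizes $\Xi$, and write $g=\|G-I\|_F$. Since $\mathrm{tr}\,\Gamma=n$ and $\mathrm{tr}\,D_0=\mathrm{tr}\,G$,
$$\Xi\ge g^2/2-e(2n+\sqrt n\,g)\ge g^2/2-0.02-0.01g.$$
Together with (7), this forces $g\le1/2$, so $G\succeq I/2$.

The matrix $Y=PW^*(uG)^{-1/2}$, which is used only in the analysis, is an isometry. The next projector is $P-YY^*$, of rank $n(u-1)$. Put $D=\tau(YY^*)$. Then $D_0=\tau(YGY^*)\succeq D/2$, and
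$$
\begin{aligned}
\mathrm{tr}\{H(D_0-D)\}&=\mathrm{tr}\{Y^*(H\otimes I)Y(G-I)\}\\
&\le\{\mathrm{tr}(H^2D)\}^{1/2}g\le\mathrm{tr}(H^2D_0)+g^2/2.
\end{aligned}
$$
Thus $\mathrm{tr}\{H(\Gamma-D)\}\le\Xi$.

The next value of $H$ is $H+(\Gamma-D)/(u-1)$. Both $\Gamma$ and $D$ are positive semidefinite with trace $n$, so $\|\Gamma-D\|_F^2\le2n^2$. By (7), the next value $e'$ of $e$ satisfies
$$e'^2\le\Big(1+\frac6{u-1}\Big)e^2+\frac{12n^3}{(u-1)^2}\le\Big(\frac u{u-1}\Big)^6e^2+\frac{12n^3}{(u-1)^2}.$$

*Iteration.* Continue until $u=u_0=d/(2n)$. At every step,
$$e^2\le(2n)^6\cdot12n^3\sum_{v\ge u_0}v^{-2}\le3072\,n^{10}/d\le(100n)^{-2},$$
so the hypothesis on $e$ persists. Each $P$ projects onto the kernel of a matrix with short rational entries. Hence all computations are exact and take polynomial time.

Let the successive sign vectors $(z_{ka})_a$ be the first $d-u_0$ rows of $Z_k$, and let its other rows be zero. The $n(d-u_0)=nd-d/2$ chosen rows of $A[Z]$ have Gram determinant $\prod\det(uG)\ge1$. Replace $A$ by $A/(2n)$ and $Z$ by $Z/(md)$. Then $|A|\le1$, $Z$ is a probe, and
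$$s_{(n-1)d+1}(A[Z])\ge s_{nd-d/2}(A[Z])\ge(2nmd)^{-nd}.$$

*Completion.* By Lemma 3, one of the polynomially many probes (4) gives smallest singular value at least $2^{-\mathrm{poly}(n,m)}$. Halve each of these probes and approximate it to $\mathrm{poly}(n,m)$ binary places. With enough places, the approximations are probes and one of them retains such a bound. Select an approximation $Z'$ that maximizes $|\det A[Z']|$. All singular values are at most one, so
$$s_{nd}(A[Z'])\ge|\det A[Z']|\ge2^{-K_1}$$
for a polynomial $K_1(n,m)$.

If $\mathbb K=\mathbb R$, replace each $Z'_k$ by its real representation of size $2d$. The resulting probe is unitarily equivalent to the direct sum of $Z'$ and its complex conjugate, so the same lower bound holds.

Neither $K_1$ nor the length of $Z'$ depends on the length of the entries of $A$. For a general tuple with $\mathrm{ds}(A)\le1/(2d)$, first round it by bisection, with an error of norm at most $2^{-K_1-1}/(10nd)$. The rounded tuple has $\mathrm{ds}\le1/d$. By Weyl's inequality, its probe satisfies (C2) for $A$ with $K_0=K_1+1$. ∎

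### 6.4 Proof of Theorem 3

(i) Let $\mathcal U$ be the range of $F$, and let $\mathcal V=\sum_kA_k\mathcal U$. By Lemma 2, $\mathcal U$ contains every $x_{ab}$ and is invariant under every $B_{ab}\hat A_k$.

Split $v\in\mathcal V\otimes\mathbb K^d$ into the component $v_0$ on the first $r$ rows and the components $v_i$, $i>r$. Since $t_i=0$, the matrix $\mathbf y$ for row $i$ annihilates $(v_0,v_i)$. Thus $v_0$ determines each $v_i$, and the map $v\mapsto(M^{-1}v_0,0)$ is injective. By invariance, its image lies in $\mathcal U\otimes\mathbb K^d$. The image omits the columns of $\mathbf x$, whose last components are nonzero. Hence $\dim\mathcal V<\dim\mathcal U$.

(ii) Put $N=(r+1)^2$. Throughout, $\Lambda$ denotes a bound of the form $2^{\mathrm{poly}(n,m,d,K)}$.

*A probe of larger rank.* By Lemma 2, for some $1\le\ell\le N$,
$$t=y_{a_0b_0}\hat A_{k_1}B_{a_1b_1}\hat A_{k_2}\cdots B_{a_{\ell-1}b_{\ell-1}}\hat A_{k_\ell}x_{a_\ell b_\ell}.$$
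Index an additional tensor factor by $0,\ldots,\ell$, put $d'=d(\ell+1)$, and define
$$Z'_k=Z_k\otimes I+\sum_{h:\,k_h=k}E_{b_{h-1}a_h}\otimes E_{h-1,h}.$$
Then $Z'/(\ell+1)$ is a probe. Moreover, $T:=\hat A[Z']=\hat A[Z]\otimes I+\Delta$, where
$$\Delta=\sum_{h=1}^{\ell}\hat A_{k_h}\otimes E_{b_{h-1}a_h}\otimes E_{h-1,h}.$$

Extend $\mathbf B,\mathbf x,\mathbf y$ by the identity on the new factor. We have $(\mathbf B\Delta)^{\ell+1}=(\Delta\mathbf B)^{\ell+1}=0$, so the leading $rd'\times rd'$ block of $T$ is invertible. Block multiplication shows that the matrices in (1), formed for $T$, are
$$\mathbf B'=(I+\mathbf B\Delta)^{-1}\mathbf B,\qquad\mathbf x'=(I+\mathbf B\Delta)^{-1}\mathbf x,\qquad\mathbf y'=\mathbf y(I+\Delta\mathbf B)^{-1}.$$
The Schur complement of the leading block is
$$\mathbf y'T\mathbf x'=\mathbf yT\mathbf x'=(M_{22}-M_{21}M^{-1}M_{12})\otimes I+\mathbf y\Delta(I+\mathbf B\Delta)^{-1}\mathbf x.$$
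Only the term with $\ell$ factors $\Delta$ contributes to its entry in row $(a_0,0)$ and column $(b_\ell,\ell)$. That entry is $\sigma=(-1)^{\ell-1}t$.

Let $\upsilon$ be row $(a_0,0)$ of $\mathbf y$, and let $\xi$ be column $(b_\ell,\ell)$ of $\mathbf x$. Set
$$G=(I+\mathbf B\Delta)^{-1}\{\mathbf B+\sigma^{-1}\xi\upsilon(I+\Delta\mathbf B)^{-1}\}. \tag{8}$$
The identities $\mathbf B'T\mathbf B'=\mathbf B'$, $\mathbf B'T\mathbf x'=0$ and $\mathbf y'T\mathbf B'=0$ give
$$GTG=G,\qquad\mathrm{rank}\,G=\mathrm{tr}(GT)=rd'+1. \tag{9}$$
In particular $\mathrm{rank}\,T>rd'$, so the columns of the $\hat A_k$ span $\mathbb K^{r+1}$. The matrix $R$ in (3) is invertible by Lemma 2. Hence $L$ is well defined and invertible too.

*The whitening bounds both tuples.* Define
$$\Psi=\Phi_B\circ\Phi_{\hat A},\qquad X_0=\sum_{a,b}x_{ab}x_{ab}^*,\qquad\phi(X)=\sum_{a,b}y_{ab}\Phi_{\hat A}(X)y_{ab}^*.$$
The map $\Psi$ takes values in the matrices supported on the leading $r\times r$ block. On that block it is formed from $A^{(r)}$ and the blocks of $M^{-1}$. Replacing $A^{(r)}$ by $L_0A^{(r)}R_0$ changes this restriction by a similarity. By (C2), every eigenvalue of $\Psi$ therefore has modulus at most $rd4^K$. So the coefficients of its characteristic polynomial $\chi$, which has degree $N$, are bounded by $\Lambda$.

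The numbers $\alpha_j=\phi\{\Psi^j(X_0)\}$ are nonnegative. By Lemma 2 and the choice of $t$ in (2),
$$\sum_{j<N}\alpha_j\le\Lambda\phi(FF^*)\le\Lambda|t|^2.$$
The map $\Psi_+=\Phi_C\circ\Phi_{\hat A}$ is the rank-one perturbation $\Psi+|t|^{-2}\phi(\cdot)X_0$. For large $|z|$, its characteristic polynomial equals
$$\chi(z)\Big(1-|t|^{-2}\sum_{j\ge0}\alpha_jz^{-j-1}\Big).$$
The coefficients of nonnegative powers of $z$ involve only $\alpha_0,\ldots,\alpha_{N-1}$, so they are bounded by $\Lambda$. They are real, because $\Psi_+$ preserves Hermitian matrices.

Let $Q=\sum_{j<N}\Psi_+^j(I)$. Every summand is positive semidefinite, so the Cayley–Hamilton theorem gives $\Psi_+^N(I)\preceq\Lambda Q$. Hence $\Psi_+(Q)\preceq\Lambda Q$. Lemma 2 gives $RR^*\preceq Q\preceq\Lambda RR^*$. With $S=(mn2^nL)^{-1}$, it also gives
$$SS^*\preceq\Phi_{\hat A}(RR^*)\preceq mn4^nSS^*.$$
It follows that
$$|L\hat AR|^2\le\frac{mn^24^n}{(mn2^n)^2}\le1,\qquad|R^{-1}CL^{-1}|^2\le\Lambda\,\mathrm{tr}\{R^{-1}\Psi_+(Q)(R^{-1})^*\}\le\Lambda. \tag{10}$$

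*The capacity.* Let $L$ and $R$ act on the first tensor factor, and put $\tilde T=LTR$ and $\tilde G=R^{-1}GL^{-1}$. The nonzero blocks of $\mathbf B$ and of $t^{-1}\xi\upsilon$ belong to $C$. By (10), the matrices
$$R^{-1}\mathbf BL^{-1},\qquad t^{-1}R^{-1}\xi\upsilon L^{-1},\qquad L\Delta R$$
all have norm at most $\Lambda$. The inverses in (8) are geometric sums with at most $\ell+1$ terms. Therefore $\|\tilde G\|\le\Lambda$.

By (9), $v=\tilde G\tilde Tv$ on a subspace of dimension $rd'+1$. Thus $s_{rd'+1}(\tilde T)\ge1/\Lambda$. Apply Lemma 3 to $L\hat AR$ and $Z'/(\ell+1)$, and then apply Lemma 1(i). This gives $\mathrm{cap}(L\hat AR)\ge1/\Lambda$. ∎

### 6.5 Proof of Theorem 4

We show by induction that, whenever Step 2 begins, $A^{(r)}$ and $Z$ satisfy (C2) with parameter $K_0(n,m)$, and $Z$ has size and length $\mathrm{poly}(n,m)$. This is clear for $r=0$.

If Step 2 returns a subspace, it is shrunk by Theorem 3(i). Otherwise, Theorem 3(ii) shows that the tuple passed to Step 4 satisfies (C1), with a parameter that is a fixed polynomial in $n$ and $m$. Theorem 1 then supplies the required scaling. When $r+1<n$, Theorem 2 supplies a probe for the scaled block. Since (C2) is unchanged by scaling, the induction hypothesis holds for $A^{(r+1)}$ with the same $K_0$.

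There are at most $n$ rounds. Steps 2 and 3 use Gaussian elimination, matrix products and polynomially many calls to $\mathrm{sel}$, all in polynomial dimension. Steps 4 and 5 are bounded by Theorems 1 and 2. This proves the operation count.

Now let the data be rational. Every round starts from the original entries and a probe of length $\mathrm{poly}(n,m)$. The entries in (1) are ratios of minors, so they have polynomial length, as do the intermediate values in Gaussian elimination (Edmonds, 1967).

By Lemma 2, each vector examined in computing $F$ is a product of $O(n^2)$ matrices of polynomial length. Thus $t$ and $C$ have polynomial length. The same argument applies next to $R$, and then to $L$. The Gram–Schmidt quantities inside $\mathrm{sel}$ are ratios of determinants formed from the listed vectors and their inner products. They are not passed on to later calls.

Steps 4 and 5 read their input only by bisection, and then compute with numbers of length $\mathrm{poly}\{n,m,\log(1/\epsilon)\}$. Applying and composing their scalings takes a bounded number of further matrix products. All lengths are therefore polynomial. ∎

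### 6.6 Proof of Corollaries 1 and 2

Run the procedure with accuracy $\eta\le\epsilon/(8n^2)$. If it returns a shrunk subspace, the capacity is zero by Lemma 1(ii). Otherwise put $X=RR^*$. By Lemma 1(i) and (iii), the capacity is positive, and
$$\frac{\det\Phi_A(X)}{\mathrm{cap}(A)\det X}=\frac{\det\Phi_{LAR}(I)}{\mathrm{cap}(LAR)}\le\Big(\frac{1+\eta}{1-2n\eta}\Big)^n\le e^\epsilon.$$
This proves Corollary 1.

For Corollary 2 we use a block reduction of the kind introduced by Garg et al. (2018). Divide the columns of a $cq\times cq$ matrix into $c$ groups of size $q$. Divide its rows into $c_j$ groups of size $n_j$ for each $j$. Form the tuple $A$ of all matrices that have one $A_{jk}$ in a row group of type $j$ and any one column group, and zeros elsewhere.

For $X\succ0$, let $Q$ be the average of its $c$ diagonal blocks. Then $\Phi_A(X)$ is block diagonal, with $c_j$ copies of $c\sum_kA_{jk}QA_{jk}^T$. Fischer's inequality and the concavity of $\log\det$ give $\det X\le(\det Q)^c$. Hence
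$$\log\det\Phi_A(X)-\log\det X\ge cq\log c+f(Q),$$
with equality when $X=I_c\otimes Q$. Thus $\log\mathrm{cap}(A)=cq\log c+\inf f$, and the matrix $X$ from Corollary 1 yields the required $Q$. ∎
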